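\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\D}{\mathbb D}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\M}{\mathcal M}\newcommand{\G}{\mathcal G}
\newcommand{\Ei}{\mathcal E}\newcommand{\gr}{\mathsf g}\newcommand{\me}{\mathfrak g}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Prob}{Prob}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{que}{Question}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Scattering on random surfaces with cusps]{Scattering matrices and resonances of random hyperbolic surfaces with cusps}
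\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the continuous spectrum of a Weil--Petersson random hyperbolic surface of genus $g$ with $n$ cusps as $g\to\infty$. For fixed $n$, the scattering matrix becomes distributed according to the circular orthogonal ensemble. The resonances lie at distance of order $1/g$ from the critical line and have the local statistics predicted by random matrix theory. When $n\to\infty$ and $n=O(\sqrt g)$, a strip of explicit width of order $n/g$ along the critical line contains only $o(g)$ resonances and embedded eigenvalues in each fixed window.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a complete hyperbolic surface of finite area with $n\ge1$ cusps. Its continuous spectrum is described by the Eisenstein series $\Ei_1,\dots,\Ei_n$. Write $s=\frac12-iu$. The zeroth Fourier coefficient of $\Ei_a$ in the $b$-th cusp is
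\[\delta_{ab}y^s+S_{ab}(u)y^{1-s},\]
and $S_X=(S_{ab})$ is the \emph{scattering matrix}. The poles of $\det S_X$ with $\re s<\frac12$ are the \emph{resonances}. We record resonances and embedded eigenvalues in one multiset $\mathcal R_X$ of points $t+i\gamma$ with $t>0$, $\gamma\geq0$. Its points with $\gamma>0$ are the zeros of $\det S_X$; equivalently, $s=\frac12-\gamma\pm it$ are resonances. Its points with $\gamma=0$ are those for which $\frac14+t^2$ is an eigenvalue.

For congruence surfaces, $S_X$ is built from $L$-functions, and embedded eigenvalues account for Weyl's law. Phillips and Sarnak \cite{PS} showed that such eigenvalues can dissolve into resonances under deformation, and this is conjectured to be the rule (see \cite{Sa}). One is led to ask what replaces them.

\begin{que}\label{q1}
Where are the resonances of a generic surface, and what does its scattering matrix look like?
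\end{que}

Physics offers a precise answer. Gutzwiller \cite{Gu} proposed cusped surfaces as a model of chaotic scattering. Bl\"umel and Smilansky \cite{BlS} predicted that the scattering matrix of a chaotic system with time reversal symmetry follows the circular orthogonal ensemble $\mathrm{COE}(n)$, the law of $VV^T$ for a Haar unitary $V$. Its dependence on the energy, and its poles, should be those of a random matrix coupled to $n$ open channels \cite{VWZ,FS,ZS}. As far as we know, these predictions have not been proved for any family of hyperbolic surfaces.

We consider the Weil--Petersson probability measure on the moduli space $\M_{g,n}$. The bottom of the spectrum is now well understood in this model. Shen and Wu \cite{SW}, whose work is our starting point, showed that a spectral gap survives when $n=O(\sqrt g)$ and disappears when $\sqrt g\ll n\ll g$. They conjectured that the gap tends to $\frac14$ for $n=o(\sqrt g)$, and this was proved in \cite{H+,Hu}. Much less is known above $\frac14$. Le Masson and Sahlsten \cite{LS} proved quantum ergodicity for Eisenstein series in large genus. For closed surfaces, Rudnick \cite{Ru} found the GOE variance for smooth eigenvalue counts. These results concern windows containing of order $g$ levels, and do not see individual resonances.

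Let $N=2\pi(2g-2+n)$ be the area, and fix a compact interval $I\subset(0,\infty)$. The density of levels in Weyl's law is
\[D(t)=\frac{N\,t\tanh \pi t}{2\pi}.\]
Let $\{\mu_j\}$ be the $\mathrm{Sine}_1$ process of unit density, the bulk limit of the GOE and of the COE. Let $\xi_j\in\R^n$ be independent standard Gaussian vectors, independent of $\{\mu_j\}$. The random matrix prediction is
\begin{equation}\label{K}
K(w)=\frac1\pi\lim_{R\to\infty}\sum_{|\mu_j|\le R}\frac{\xi_j\xi_j^T}{\mu_j-w},\qquad \mathbf S(w)=\frac{K(w)-i}{K(w)+i}.
\end{equation}
We prove

\begin{theorem}\label{t1}
Fix $n\geq1$. Let $X\in\M_{g,n}$ be Weil--Petersson random and let $t$ be uniform in $I$. As $g\to\infty$, the following convergences in law hold conditionally on $X$, in probability.
\begin{enumerate}
\item $S_X(t)$ converges to $\mathrm{COE}(n)$.
\item The function $w\mapsto S_X(t+w/D(t))$ converges to $\mathbf S$, locally uniformly in $\im w>0$.
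\item The point process $D(t)(\mathcal R_X-t)$ in the closed upper half-plane converges to the zero set of $\det\mathbf S$. This set lies in the open half-plane and has on average one point per unit of horizontal length.
\end{enumerate}
\end{theorem}

\noindent Thus a single typical surface displays these statistics as $t$ runs through $I$. By (3), almost all the levels predicted by Weyl's law are resonances, at distance of order $1/g$ from the critical line. This answers Question \ref{q1} in large genus.

When the number of cusps grows, the resonances leave the critical line together. Our second result holds throughout the range in which \cite{SW} provides a spectral gap.

\begin{theorem}\label{t2}
Assume that $n=n(g)\to\infty$ and $n=O(\sqrt g)$, and put
\[\gamma_*(t)=\frac{n}{2N\,t\tanh\pi t}.\]
\begin{enumerate}
\item For every $\beta>0$, with $\gamma=\beta n/N$,
\[\lim_{g\to\infty}\int_I\Big|\frac1n\E\Tr (S_X^*S_X)(t+i\gamma)-\frac{\gamma_*(t)}{\gamma_*(t)+\gamma}\Big|\,dt=0.\]
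\item For every $\epsilon>0$,
\[\lim_{g\to\infty}\Prob\Big(\#\{t+i\gamma\in\mathcal R_X;\ t\in I,\ \gamma\le(1-\epsilon)\gamma_*(t)\}>\epsilon g\Big)=0.\]
\end{enumerate}
\end{theorem}

\begin{rem*}
Part (1) says that a wave entering through a cusp stays in the surface for an exponential time of mean $1/2\gamma_*$. The line $\gamma=\gamma_*$ is the edge of the resonance cloud in random matrix theory \cite{FS,ZS}. We do not prove that it is attained. Both theorems average over $t$, give no rate, and allow $o(g)$ exceptional levels.
\end{rem*}

The proofs deform $X$ near a random point, in a way that almost preserves the Weil--Petersson volume. A golden rule argument, which is the mechanism behind \cite{PS}, then shows that every quasimode is locally Gaussian. The spectral gap enters at this step. From this we determine the resolvent near a random point down to the scale $1/g$. Finally we show that a cusp of a random surface is a puncture at a random point, which turns the resolvent into the scattering matrix.

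Gaussianity of quasimodes was discovered for random regular graphs by Backhausz and Szegedy \cite{BS}, by an entropy method. An analogue for surfaces was proposed in \cite{ABL}. Bulk universality for such graphs was recently proved in \cite{HHW,OA}; the route of \cite{HHW} goes through Gaussian eigenvectors and the loop equations of \cite{BH}. We do not use these results. We identify the limit through its unitary invariance, in the spirit of \cite{BO,AW}. The comparison of metrics in Section \ref{s:cusp} goes back to Brooks \cite{Br}.

\subsection*{Notations}
We always assume $0\le n=O(\sqrt g)$. We write $f\prec h$ for $f\le Ch$. The constant may depend on $I$, on the bound for $n/\sqrt g$, on the parameter $r$ below and on test functions, but not on $g$. The pairing $\la\cdot,\cdot\ra$ is bilinear, $\|\cdot\|$ is the $L^2$ norm, $\Delta\geq0$, and $G(z)=(\Delta-z)^{-1}$.

\subsection*{Plan of the paper}
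Section \ref{s:pre} collects background. Section \ref{s:def} introduces the deformation, and Section \ref{s:gauss} proves that quasimodes are Gaussian. Section \ref{s:res} determines the resolvent near a random point, and Section \ref{s:cusp} punctures the surface there. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s:proof}. Section \ref{s:open} states an open question.

\section{Preliminaries}\label{s:pre}
\subsection{Waves on the disk}
Let $\D$ be the hyperbolic disk, with coordinate $\zeta$, standard unit vector $o$ at the origin, and polar coordinates $(d,\theta)$. Let $\mathsf G$ be its group of orientation preserving isometries. For $E=\frac14+t^2$, a \emph{wave} is a solution of $\Delta u=Eu$ on $\D$. Let $\varphi$ be the radial wave equal to $1$ at the origin, and put $\rho=\tanh(\pi t)/4\pi$. The boundary value $G_0=G_\D(E+i0)$ of the resolvent satisfies
\[\im G_0(x,x')=\pi\rho\,\varphi(d(x,x'))=\pi\rho\sum_{a\in\mathbb Z}e_a(x)e_a(x').\]
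Here $e_a$ is a real wave with angular part $\cos a\theta$ for $a\ge0$ and $\sin a\theta$ for $a<0$. Put $P=\re G_0$. For $f\in C_c^\infty(\D)$, the function $G_\D(z)f$ and its derivatives are $O(e^{-d/2})$, uniformly as $z$ approaches $E$.

\subsection{Frames}
A \emph{frame} $p$ is a unit tangent vector of $X$. It determines a covering $\pi_p:\D\to X$ sending $o$ to $p$. For a function or tensor $k$ on $\D$, let $k_p$ be its sum over the fibres of $\pi_p$. For $v$ on $X$, let $\tilde v=v\circ\pi_p$. The Liouville measure $dp$ has mass $N$, and $\Av$ is the average over $p$. In an expectation $\E$, the frame $p$ is uniform. We have
\begin{equation}\label{young}
\|\la v,k_p\ra\|_{L^2(dp)}\le\|k\|_{L^1}\|v\|.
\end{equation}
Let $z\notin\R$ be fixed and $k$ compactly supported. If $\vartheta$ cuts off smoothly to a large ball embedded by $\pi_p$, then
\begin{equation}\label{loc}
\|G(z)k_p-(\vartheta\, G_\D(z)k)_p\|_{H^2(X)}=o(1)\|k\|
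\end{equation}
as the radius of the ball tends to infinity. To see this, apply $\Delta-z$.

Put $W_{\alpha,p}=(e^{-\alpha d})_p$ for $\alpha>1$. If $\inj(p)\ge1$ and the systole is bounded below, then
\begin{equation}\label{W}
W_{\alpha,p}\prec1,\qquad \int_X W_{\alpha,p}(x)\,(\Delta+1)^{-2}(x,x)\,dx\prec1 .
\end{equation}
The first bound holds because the orbit of the origin is separated. For the second, $(\Delta+1)^{-2}(x,x)$ is bounded outside the cusps and is $O(y)$ in them. The horocyclic mean of $W_{\alpha,p}$ decays like $y^{1-\alpha}$, by comparison with the resolvent kernel at $s=\alpha$.

\subsection{Typical surfaces}
\begin{lemma}\label{typ}
\begin{enumerate}
\item The expected number of simple closed geodesics of length at most $R$ is $\prec R^2e^R$.
\item For each $R$, with probability tending to $1$, the horoball of boundary length $R$ at a given cusp is embedded.
\item $\lim_{r\to0}\limsup_{g\to\infty}\Prob(\operatorname{spec}\Delta\cap(0,r)\ne\emptyset)=0$.
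\end{enumerate}
\end{lemma}
\begin{proof}
We use Mirzakhani's integration formula and the following volume bounds, from \cite{Mi} and \cite[Section 3]{SW}. A boundary of length $\ell$ multiplies the volume by at most $e^{\ell/2}$. One has $V_{g-1,n+2}\prec V_{g,n}$ and $V_{g-1,n+1}+V_{g,n-1}\prec V_{g,n}/g$. Finally, sum $V_{g_1,n_1}V_{g_2,n_2}/V_{g,n}$ over the types of separating curves with Euler characteristic at most $-2$ on both sides; this sum is $\prec g^{-1/2}$.

The remaining separating types contribute $O((1+n^2)/g)$, and (1) follows. If (2) fails, the cusp lies in a pair of pants whose other boundaries are cusps or geodesics of length $O_R(1)$. The expected number of such pants with connected complement is $O_R(n/g)$. If the complement is disconnected, one of the geodesics is of the separating type above. Part (3) follows from \cite[Theorems 2 and 3]{SW} and Cheeger's inequality.
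\end{proof}

A point with $\inj\le R$ lies on a simple loop of length at most $2R$. Hence by (1) such points have expected area $O_R(n+1)$. Choose $R_g\to\infty$ slowly. Let $\mathcal A_r$ be the set of $X$ with systole and spectral gap at least $r$ and with $\operatorname{Area}\{\inj\le4R_g\}\le N/R_g^2$. Then
\[\lim_{r\to0}\liminf_{g\to\infty}\Prob(\mathcal A_r)=1.\]
We fix $r$, and call $X$ \emph{typical} if it is $2$-bi-Lipschitz to a surface in $\mathcal A_r$. At the end of each argument we let $r\to0$.

Let $\omega$ be a smooth weight equal to $1$ outside the horoballs $y\geq1$ and to $y^{-g^{-1/4}}$ for $y\ge2$. We choose it so that the derivatives of $\log\omega$ are $O(g^{-1/4})$. Put $\|\phi\|_*=\|\omega\phi\|/\sqrt N$. By \eqref{loc}, on typical surfaces
\begin{equation}\label{dos}
N^{-1}\Tr(\omega\,\im G(z)\,\omega)\to\im G_\D(z)(o,o)\qquad\text{for fixed }z\notin\R;
\end{equation}
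the cusps contribute $O(ng^{1/4}/N)$.

The spectral gap gives decay of matrix coefficients (see \cite{CHH}). There is $\delta=\delta(r)\in(0,\frac12)$ such that every function $a$ of mean zero on the frames of a typical surface satisfies
\begin{equation}\label{mix}
|\Av\, a(p\gr)a(p\gr')|\prec e^{-\delta d(\gr o,\gr'o)}\Av(a^2+(\partial_\theta a)^2),\qquad \gr,\gr'\in\mathsf G .
\end{equation}

\subsection{Scattering theory}
We use the following standard facts \cite{Iw,LP}. Let $u=t+i\gamma$, $z=\frac14+u^2$, $t\in I$ and $0<\gamma\le1$.
\begin{enumerate}
\item[(S1)] If $k$ is supported below height $Y$, the zeroth coefficient of $G(z)k$ above that height in the cusp $a$ is $\la k,\Ei_a\ra y^{1-s}/(2s-1)$. The other modes decay exponentially. Since $\im\la\bar k,Gk\ra=\im z\,\|Gk\|^2$, we have $\sum_a|\Ei_a(x)|^2\prec\im G(z)(x,x)$ below height $2$.
\item[(S2)] Let $\Lambda$ remove the zeroth coefficients above height $1$. The Maass--Selberg relation gives $\|S\|\le1+O(\gamma)$ and
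\[2\gamma\sum_a\|\Lambda\Ei_a\|^2=\Tr(1-S^*S)+O(n\gamma).\]
\item[(S3)] $S$ is symmetric, and unitary on $\R$. In $\im u>0$ it is bounded, apart from simple poles on the imaginary axis coming from eigenvalues below $\frac14$. Hence there is a Blaschke--Potapov product $\mathsf B$, of degree at most the number of these eigenvalues, such that $\Theta=\mathsf BS$ is an inner function.
\end{enumerate}
Define an even positive measure on $\R$ by
\[\nu_X=\sum_{\frac14+t_j^2\text{ an eigenvalue},\ t_j\geq0}(\delta_{t_j}+\delta_{-t_j})+\frac1{2\pi}\,\partial_t\arg\det\Theta(t)\,dt .\]

\begin{lemma}\label{weyl}
A typical surface has $o(N)$ eigenvalues below $\frac14$. For every function $h$ with Fourier transform in $C_c^\infty(\R)$, one has $\int h\,d\nu_X=\int hD\,dt+o(N)$.
\end{lemma}
\begin{proof}
Apply the Selberg trace formula to an even $h$. The parabolic terms are $O(n)$. The hyperbolic terms are $o(N)$, by the bounds on the systole and on the thin part. Take first $h\geq0$ with nonnegative Fourier transform and $h(0)=1$. An eigenvalue below $\frac14$ contributes at least $1$ to the spectral side, and its pole, if it has one, contributes at least $-\frac12$. The other terms are nonnegative. Since $\int hD/N$ can be made arbitrarily small, there are $o(N)$ such eigenvalues. They are therefore negligible for every $h$, which gives the second claim.
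\end{proof}

\section{Local deformations}\label{s:def}
\subsection{The vector field}
The tangent space of $\M_{g,n}$ at $X$ consists of the \emph{TT tensors} $A$, the real parts of integrable holomorphic quadratic differentials. The Weil--Petersson metric is a multiple of their $L^2$ metric \cite{Tr,Wo}. They decay exponentially in the cusps. On typical surfaces, $|A|\prec\omega\|A\|_\infty$ and $\|A\|_\infty\prec\|A\|$.

We lift each path in $\M_{g,n}$ to a path $\me_\tau$ of hyperbolic metrics on one surface, with TT velocity. The area form is then constant. We transport frames by $\dot p=-\frac12\me^{-1}\dot\me\, p$, which preserves $dp$. The derivative $\partial_A$ in the direction $A$ satisfies
\[\partial_A\Delta=H_A,\qquad H_Av=\la A,\Hess v\ra,\qquad \partial_Ak_p=(Z_Ak)_p .\]
Here $Z_A$ is the vector field on $\D$ with $\mathcal L_{Z_A}\me_\D=\pi_p^*A$ that vanishes and has symmetric derivative at the origin. On each ball it is bounded by a multiple of $\sup|\pi_p^*A|$ over a larger ball.

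Let $h$ be the multiple of $\re d\zeta^2$ for which $\la h_p,A\ra=A(p,p)$ for all TT tensors $A$. It exists by the mean value property, and $|h|\asymp e^{-2d}$. Let $Z$ be the vector field on $\D$ attached to $h$ as above. Let $L$ be the vector field on the manifold of pairs $(X,p)$ that deforms $X$ in the direction $h_p$.

Suppose that a function $\Xi$ of $X$ satisfies $|\partial_A\Xi|\le\lambda\|A\|_\infty$. Taking $A=\int\pm h_p\,dp$, which is bounded by $\int_\D|h|$, we get
\begin{equation}\label{lip}
\Av|L\Xi|\prec\lambda/N .
\end{equation}
Put $\chi=\chi_1(X)\chi_2(p)$, where
\[\chi_1=(1-\operatorname{dist}(X,\mathcal A_r))_+,\qquad \chi_2=\min(1,(\inj(p)-R_g)_+),\]
and the distance is defined by the norm $\|A\|_\infty$. The function $\chi$ is Lipschitz and compactly supported. Surfaces in its support are typical.

\begin{proposition}\label{div}
The divergence for the measure $dX\,dp$ satisfies $\E|\dv(\chi L)|\to0$.
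\end{proposition}
\begin{proof}
By \eqref{lip}, $\E|L\chi_1|\prec1/N$. Also $|L\chi_2|\prec R_g$, on a set of frames of mass at most $N/R_g^2$. It remains to estimate $\dv L$.

Let $A_j$ be a local orthonormal basis of TT tensors, parallel along the geodesics issuing from $X$. Then $L=\sum_jA_j(p,p)\partial_{A_j}$, and each $\partial_{A_j}$ is divergence free at $X$. Along the geodesic $\me_\tau$ with velocity $A_j$, put $Y_j=\me\,\partial_\tau(\me^{-1}\dot\me)$. Then $\dv L=Y(p,p)$, where $Y=\sum Y_j$. Each $Y_j$ is traceless. By the geodesic equation it is orthogonal to the TT tensors.

For a compactly supported vector field $U$ we have $\int\operatorname{tr}(\me^{-1}\dot\me\,\me^{-1}\mathcal L_U\me)=0$ for all $\tau$. Differentiating gives $\la Y_j,\mathcal L_U\me\ra=-\frac12\int U(|A_j|^2)$. Thus $\dv Y=\frac14d\mathfrak b$, where $\mathfrak b=\sum|A_j|^2$. The traceless Hessian satisfies $\dv\Hess^0f=-\frac12d(\Delta+2)f$, and it is orthogonal to the TT tensors. Hence
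\[Y=-\tfrac12\Hess^0(\Delta+2)^{-1}\mathfrak b,\qquad \|Y\|\prec\|\mathfrak b-c\|\quad\text{for every constant }c.\]
The function $\mathfrak b$ is bounded. It is a multiple of the mean of $h_p(p,p)$ over directions, so it tends to a constant as $\inj\to\infty$. Therefore $\|Y\|^2=o(N)$.
\end{proof}

\subsection{The action on waves}
Put $\mathsf b(u,u')=\int_\D h(\nabla u,\nabla u')=-\la H_hu,u'\ra$ and $B_{ab}=\pi\rho\,\mathsf b(e_a,e_b)$. The matrix $B$ only connects angular frequencies that differ by $2$.

\begin{lemma}\label{alg}
We have $\la H_h\varphi,e_2\ra\ne0$ and $B_{11}\ne0$. Let $R=\sum R_{ab}\,e_a\otimes e_b$ be a wave in each variable. If all $\mathsf G$-translates of $R$ anticommute with $B$, then $R=0$.
\end{lemma}
\begin{proof}
In polar coordinates, $H_h\varphi$ is a nonzero multiple of
\[\cosh^{-4}(d/2)\,(\varphi''-\coth d\ \varphi')\cos2\theta.\]
The factor after $\cosh^{-4}(d/2)$ is a second derivative of $\varphi(d(x,\cdot))$ in $x$, so it is a nonzero multiple of $e_2$. This proves the first claim.

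The complex Killing fields $V_-=\partial_\zeta-\bar\zeta^2\partial_{\bar\zeta}$ and $V_+=\overline{V_-}$ lower and raise the angular frequency $a$ by one. On waves,
\[[V_+,V_-]=2a,\qquad V_+V_-=-(E+a^2-a),\]
so $V_\pm$ are invertible on finite Fourier sums. Since $\mathcal L_{V_-}d\zeta^2=0$, the part of $B$ coming from $d\zeta^2$ commutes with $V_-$. It raises $a$ by two. Hence $B=cV_-^{-2}+\bar cV_+^{-2}$, and $c\ne0$ by the first claim. So the block of $B$ on $e_{\pm1}$ is nonzero. It is traceless by rotation symmetry and diagonal by reflection symmetry, whence $B_{11}\ne0$.

Using rotations, every translate of $R$ anticommutes with $V_-^{-2}$, hence with $V_-^2$. Differentiating twice in the translation, we see that $R$ anticommutes with
\[[V_+,[V_+,V_-^2]]=4(3a^2+E).\]
This operator is diagonal and positive, so $R=0$.
\end{proof}

\section{Gaussian quasimodes}\label{s:gauss}
\begin{proposition}\label{gauss}
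Fix $E>\frac14$ and $f\in C_c^\infty(\D;\R^m)$. Let $\phi:X\to\R^m$ be random functions, coupled to $X$ in any way. Assume that $\|\phi\|_*$ is tight and $\|(\Delta-E)\phi\|_*\to0$ in probability. Let $\nu_g$ be the law of $Y(p)=\la\phi,f_p\ra$ when only $p$ is random. Then every limit in distribution of $\nu_g$ is almost surely a centred Gaussian law, possibly $\delta_0$. The same holds if $E$ is random and independent of $X$.
\end{proposition}
\begin{proof}
For $F_1,F_2\in C_c^\infty(\R)$ put
\[c_i=\Av F_i'(Y),\qquad F=c_2F_1-c_1F_2,\qquad \St(\phi)=\Av\,YF(Y).\]
Note that $\Av F'(Y)=0$. The functional $\St$ is bounded, and Lipschitz for $\|\cdot\|_*$. If it vanishes for a law $\nu$ and all $F_1,F_2$, then $y\nu=-c\nu'$ for a constant $c$, so $\nu$ is Gaussian. It therefore suffices to show that the supremum of $\St$ over the quasimodes in question tends to $0$ in probability. This also covers random $E$.

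Suppose not. Replace $\phi$ by a spectral projection of $\omega\phi$. We find $r,\theta>0$ and a subsequence with the following property. For each fixed $\eta>0$ and large $g$, with probability at least $\theta$, the surface lies in $\mathcal A_r$ and carries a function $\phi_0$ such that
\begin{equation}\label{bad}
\|\phi_0\|^2\le N/\theta,\qquad \phi_0=1_{[E-\eta,E+\eta]}(\Delta)\phi_0,\qquad \St(\phi_0)\ge\theta .
\end{equation}
In Steps 1 and 2, $\eta\le1$ is fixed and $g\to\infty$. Implied constants do not depend on $\eta$.

\smallskip\noindent\underline{Step 1: a smooth way to select $\phi_0$.}
Let $\xi$ be $\R^m$-valued white noise on $X$. Put $z_0=E+i\eta$ and
\[\Phi=\kappa\sqrt\eta\,G(z_0)\xi,\qquad \phi=\im\Phi .\]
By \eqref{dos}, the mean of $\|\Phi\|_*^2$ is $\prec\kappa^2$. For each $X$, tilt the law of $\xi$ by $\exp(b\eta N\St(\phi))$, and write $\la\!\la\cdot\ra\!\ra$ for the tilted mean.

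If \eqref{bad} holds, then $\phi_0=\kappa\sqrt\eta\,\im G(z_0)\xi_0$ with $\|\xi_0\|^2\prec\eta N/\kappa^2$. Shift $\xi$ by $\xi_0$ and use Jensen's inequality. The logarithm of the normalising constant is at least $b\eta N(\theta-C\kappa)-C\eta N/\kappa^2$. It is also at most $b\eta N\la\!\la\St\ra\!\ra$. Fix $\kappa$ small and then $b$ large. We obtain
\begin{equation}\label{low}
\E\,\chi_1\la\!\la|\St|\ra\!\ra\ge\theta^2/2 .
\end{equation}
The tilted law has relative entropy $\prec\eta N$. Before tilting, $\log\E\exp(\frac\eta4\|\omega\Phi\|^2)\prec\eta N$ by \eqref{dos}. The entropy inequality gives $\la\!\la\|\Phi\|_*^2\ra\!\ra\prec1$.

We differentiate with $\xi$ fixed, which is legitimate because the area form is constant. Then $\partial_A\Phi=-G(z_0)H_A\Phi$. Bochner's formula gives $\|\Hess G(z_0)\|\prec1/\eta$. Hence
\begin{equation}\label{slow}
|\partial_A\St|+|\partial_Ac_i|\prec\eta^{-1}\|A\|_\infty\|\Phi\|_* .
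\end{equation}
By \eqref{lip}, the derivative of $b\eta N\St$ along $L$ has bounded mean absolute value. Write $\mathbf E=\E\,\chi\la\!\la\cdot\ra\!\ra$. Integration by parts and Proposition \ref{div} give
\begin{equation}\label{bv}
|\mathbf E\,L\Xi|\prec\sup|\Xi|
\end{equation}
for bounded differentiable functions $\Xi(X,p,\xi)$ with $\mathbf E|L\Xi|<\infty$.

\smallskip\noindent\underline{Step 2: the response of a nonlinear function of $\phi$.}
The functions $v^i=\int F(Y(p'))f^i_{p'}\,dp'$ are bounded, and $N\St=\sum_i\la\phi^i,v^i\ra$. Fix $i$, write $v=v^i$, and for $0<\epsilon\le1$ put
\[\psi=\epsilon\, G(E+i\epsilon)v,\qquad \Psi_k(p)=\la\psi,k_p\ra .\]
Note that $\|\psi\|\prec\sqrt N$. For $k\in C_c^\infty(\D)$ let $k^\epsilon=Zk-H_hG_\D(E+i\epsilon)k$. This converges in $L^1$ as $\epsilon\to0$. We claim that
\begin{equation}\label{resp}
\limsup_{g\to\infty}\mathbf E|L\Psi_k-\Psi_{k^\epsilon}|\le C_k\,\epsilon ,
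\end{equation}
with $C_k$ independent of $\eta$ and $\epsilon$.

With $u=G(E+i\epsilon)k_p$, we have
\[L\Psi_k=\la\psi,(Z_{h_p}k)_p\ra-\la\psi,H_{h_p}u\ra+\epsilon\la Lv,u\ra .\]
Write $[u]^2=\int W_{2,p}|u|^2$. Then $\mathbf E([\Phi]^2+[\psi]^2)\prec1$. On the support of $\chi$ we have $\inj(p)\to\infty$. So $Z_{h_p}\to Z$ locally, and \eqref{loc} gives $[u]\prec1$. It also shows that the first two terms equal $\Psi_{k^\epsilon}+o(1)[\psi]$.

There are three contributions to $\epsilon\la Lv,u\ra$. The derivatives of the test functions $f_{p'}$ contribute $\prec\epsilon[u](1+[\Phi])$. The derivatives of $c_1,c_2$ contribute at most $C_\epsilon\sqrt N\sum|Lc_j|$. This has mean $o(1)$ by \eqref{lip} and \eqref{slow}.

The last contribution comes from $L\phi=-\im(G(z_0)H_{h_p}\Phi)$. Put $a=F'(Y)$. The contribution is a linear combination of the terms
\begin{equation}\label{main}
\epsilon\int_\D\tilde\Phi^l\,\big\la h,\Hess\widetilde{G(z_0)w}\big\ra,\qquad w=\int a(p')\la u,f^i_{p'}\ra f^l_{p'}\,dp',
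\end{equation}
and of the same terms with $\Phi$ and $z_0$ conjugated. By \eqref{loc}, applied twice, we may replace both resolvents by those of $\D$, with an error $o(1)[\Phi]$. The Hessian at $x\in\D$ then becomes $\int_{\mathsf G}a(p\gr)\varkappa_x(\gr)\,d\gr$, where $\varkappa_x$ does not depend on $p$ and
\[|\varkappa_x(\gr)|\prec e^{-d(\gr o)/2}e^{-d(\gr o,x)/2}\le e^{d(x)/2}e^{-d(\gr o)} .\]
Now $a$ has mean zero, and $\Av(\partial_\theta a)^2\prec\|\Phi\|_*^2$. The mean of $e^{-\delta d(\gr o,\gr'o)}$ over the angle between the two points is $\prec e^{-\delta d(\gr o)-\delta d(\gr'o)}$. By \eqref{mix}, the Hessian at $x$ therefore has root mean square $\prec e^{d(x)/2}(1+\|\Phi\|_*)$ over $p$. On the support of $\chi$, the root mean square of $\tilde\Phi(x)$ is $\prec e^{d(x)/4}\|\Phi\|_*$. Since $|h|e^{3d/4}$ is integrable, \eqref{main} has mean absolute value $\prec\epsilon$. This proves \eqref{resp}.

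\smallskip\noindent\underline{Step 3: $v$ has no spectral mass at $E$.}
Let $\eta=\eta_g\to0$ so slowly that the above holds for the countably many $\epsilon$ and $k$ that we use. Let $\varsigma_g$ be the spectral measure of $v/\sqrt N$ for $\Delta-E$, averaged with the weight $\E\chi_1\la\!\la\cdot\ra\!\ra$. Pass to a vague limit $\varsigma$. Write $\lim^*=\limsup_{\epsilon\to0}\limsup_{g\to\infty}$. The multiplier $\epsilon x/(x^2+\epsilon^2)$ that defines $\re\psi$ is bounded and tends to $0$ pointwise. Thus $\lim^*\mathbf E\|\re\psi\|^2/N=0$.

Take $k$ real and radial with $\pi\rho\la k,\varphi\ra=1$. Then $-\im k^\epsilon\to k'=H_h\varphi$ in $L^1$. Put $U=\re\Psi_k$. By \eqref{young} and \eqref{resp},
\[\lim\nolimits^*\mathbf E\,U^2=0,\qquad \lim\nolimits^*\mathbf E|LU-\im\Psi_{k'}|=0 .\]
Let $k''\in C_c^\infty$ be real with $\|k''-k'\|_{L^1}\le\delta'$, and put $J=\im\Psi_{k''}$. By \eqref{resp}, $\lim^*\mathbf E|LJ|<\infty$. Apply \eqref{bv} to $\Xi=\lambda\arctan(U/\lambda)\arctan J$:
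\[\mathbf E\,\frac{J\arctan J}{1+(U/\lambda)^2}\prec\lambda(1+\mathbf E|LJ|)+\mathbf E|LU-J| .\]
Take $\lim^*$, then let $\lambda\to0$, and then $\delta'\to0$. Since $\im\Psi_{k'}$ is bounded in $L^2$, we conclude that $\lim^*\mathbf E|\im\Psi_{k'}|=0$.

The function $p\mapsto\la v,k'_p\ra$ is bounded, so its mean product with $\im\Psi_{k'}$ also tends to $0$. Up to $o(1)$, that product is
\[\int\frac{\epsilon^2}{x^2+\epsilon^2}\,q(E+x)\,d\varsigma_g(x),\]
where $q(\Delta)$ is the operator $u\mapsto\int\la u,k'_p\ra k'_p\,dp$. The function $q$ is continuous and nonnegative. By Lemma \ref{alg}, $q(E)=\sum_a\la k',e_a\ra^2>0$. Hence $\varsigma(\{0\})=0$, and so $\lim^*\E\chi_1\la\!\la\|\psi\|^2\ra\!\ra/N=0$.

Finally, $(\Delta-E)\phi=\eta\re\Phi$, so
\[\la\phi^i,v\ra=\la\tfrac\eta\epsilon\re\Phi^i-i\phi^i,\psi\ra .\]
Conjugation by $\omega$ changes $G(E+i\epsilon)$ by $o(1)$ in norm, and $v$ is bounded. Therefore $\|\omega^{-1}\psi\|=\|\psi\|+o(\sqrt N)$. Cauchy--Schwarz now gives $\E\chi_1\la\!\la|\St|\ra\!\ra\to0$, contradicting \eqref{low}.
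\end{proof}

\section{The resolvent near a random point}\label{s:res}
From now on $E=\frac14+t^2$ with $t$ uniform in $I$. A spectral parameter $z=z_g(E)$ is \emph{admissible} if $0<\im z\to0$ and $|\re z-E|\prec\im z$, uniformly in $E$.

\subsection{Limit kernels}
We need to choose the spectral parameter at random. Let $z_\ell$ be a finite family that is admissible uniformly in $\ell$. Let $\theta_\ell(X,E)\ge0$ be weights, Lipschitz in $X$, with
\begin{equation}\label{wts}
\sum\theta_\ell\le1,\qquad \E\,\chi\sum\theta_\ell\succ1,\qquad \E\,\chi\sum|L\theta_\ell|\to0 .
\end{equation}
Sample $(X,p,E,\ell)$ with density proportional to $\chi\theta_\ell$. Let $\tilde G$ be the kernel of $G(z_\ell)$ lifted to $\D\times\D$ by $\pi_p$. A single $z$ with weight $1$ is allowed.

The norm of $\tilde G$ in $L^2(e^{-\alpha d}\otimes e^{-\alpha d})$ is the Hilbert--Schmidt norm of $W^{1/2}GW^{1/2}$, where $W=W_{\alpha,p}$. By \eqref{W}, the spectrum above a large constant contributes $O(1)$ to it. The rest is the Cauchy transform of a measure with values in a Hilbert space, whose total variation is $O(1)$, again by \eqref{W}. The nontangential maximal function of such a transform satisfies the weak $(1,1)$ inequality in $E$ \cite[Chapter II]{St}. So the supremum of this norm over $\ell$ is tight. Likewise, the nontangential maximal function of $N^{-1}\Tr(\omega\im G\,\omega)$ is tight.

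On large balls, $\tilde G-G_\D(z_\ell)$ is an eigenfunction in each variable. By elliptic regularity, $\tilde G$ has subsequential limits in law in the above norms, for all $\alpha>1$. A limit has the form
\[\G=P+\pi\rho\sum_{a,b}M_{ab}\,e_a\otimes e_b,\qquad M=M^T,\quad \im M\ge0 .\]
Its law is $\mathsf G$-invariant, and $M=i$ corresponds to $\G=G_0$.

Put $|\!|\!|u|\!|\!|^2=\int e^{-3d/2}(|u|^2+|\nabla u|^2)$ and $m_a=|\!|\!|e_a|\!|\!|^2$. For eigenfunctions, Caccioppoli's inequality controls the gradient term by the other one. Thus
\begin{equation}\label{sum}
\sum m_a<\infty,\qquad \sum m_am_b|M_{ab}|^2<\infty,\qquad |B_{ab}|\prec\sqrt{m_am_b}.
\end{equation}
For a finite set $J$ of indices, let $M^J$ be the corresponding block and $C^J=(M^J-i)(M^J+i)^{-1}$.

\begin{proposition}\label{inv}
There is a real antisymmetric matrix $T=T(E)$, with finitely many nonzero entries in each row, such that the vector field
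\[\dot M=TM-MT+B+MBM\]
has the following properties.
\begin{enumerate}
\item If a polynomial in the real and imaginary parts of the entries of $M$ vanishes almost surely, so does its derivative along $\dot M$.
\item If $\sup_{a\in J,\,c\notin J}\E|M_{ca}|^2<\infty$, then for every smooth $\Xi$ the derivative of $\Xi(C^J)$ along $\dot M$ has mean zero.
\end{enumerate}
This also holds conditionally on $E$, and jointly for finitely many spectral parameters.
\end{proposition}
\begin{proof}
Run the flow of $L$ for a small time $\tau$, keeping $E$ and $\ell$ fixed. The law of $(X,p,E,\ell)$ changes in total variation by at most a constant times $\tau\sum\E|\dv(\chi\theta_\ell L)|$, which tends to $0$. So along a subsequence, the kernels at time $0$ and at each small rational time $\tau$ converge jointly to kernels $\G$ and $\G^\tau$ with the same law.

The isometries from the lifted metrics to $\D$ converge locally smoothly to the flow $\Phi_\tau$ of $Z$. All these maps preserve area and are $e^{O(\tau)}$-bi-Lipschitz. For $f,f'\in C_c^\infty$ put $u^\tau=(\G^\tau f)\circ\Phi_\tau$ and $u'=\G f'$. Unfolding the second resolvent identity and passing to the limit gives
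\begin{multline}\label{id}
\la(\G^\tau-\G)f,f'\ra=\la u^\tau,f'\circ\Phi_\tau-f'\ra+\la f\circ\Phi_\tau-f,u'\ra\\
+\int_0^\tau\mathsf b(u^\tau\circ\Phi_\sigma^{-1},u'\circ\Phi_\sigma^{-1})\,d\sigma .
\end{multline}
The passage to the limit is justified because $|h|$ decays faster than the weight $e^{-3d/2}$, even after distortion by $\Phi_\sigma$. For $f,f'$ in a bounded set of test functions, it follows that
\begin{equation}\label{diff}
|\la(\G^\tau-\G)f,f'\ra|\prec\tau(1+|\!|\!|\G^\tau f|\!|\!|)(1+|\!|\!|\G f'|\!|\!|).
\end{equation}
Since the $\G^\tau$ have one law, $\G^\tau\to\G$ in probability as $\tau\to0$. Then \eqref{id}, divided by $\tau$, converges in probability to
\[\la\G f,Zf'\ra+\la Zf,\G f'\ra+\mathsf b(\G f,\G f').\]
Let $f_a$ be $e_a$ times a radial bump, normalised by $\la f_a,e_a\ra=1$. Taking $f=f_a$ and $f'=f_b$, we get
\[\tau^{-1}(M^\tau-M)\to Q+TM+MT^T+MBM,\qquad T_{ac}=\la e_c,Zf_a\ra+\mathsf b(Pf_a,e_c),\]
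where $Q$ is real and deterministic. The identity \eqref{id} also holds on $\D$ itself, with $\G^\tau=\G=G_0$. So the limit vanishes at $M=i$. This gives $Q=B$ and $T^T=-T$.

Part (1) follows, because the polynomial vanishes at both $M$ and $M^\tau$.

For (2), put $\Gamma=(M^J+i)^{-1}$, so that $C^J=1-2i\Gamma$ and $\Gamma^\tau-\Gamma=-\Gamma^\tau(M^\tau-M)^J\Gamma$. Both $\Gamma$ and $M^J\Gamma$ are bounded. Apply \eqref{diff} to the combinations of the $f_a$ given by the columns of $\Gamma^\tau$ and $\Gamma$. We obtain
\[|\Gamma^\tau-\Gamma|\prec\tau\,\mathcal N^\tau\mathcal N,\qquad \mathcal N^2=1+\sum_{a\in J,\,c\notin J}m_c|M_{ca}|^2 .\]
Here $\mathcal N^\tau$ has the law of $\mathcal N\in L^2$. The difference quotients of $\Xi(C^J)$ are therefore uniformly integrable, and they have mean zero.
\end{proof}

\subsection{Above the scale $1/N$}
\begin{proposition}\label{meso}
If $z$ is admissible and $N\im z\to\infty$, then $\tilde G\to G_0$ in probability.
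\end{proposition}
\begin{proof}
\underline{Step 1: a dichotomy.} Consider any family satisfying \eqref{wts} with $N\min_\ell\im z_\ell\to\infty$. We show that almost surely $\im M=0$ or $M=i$.

Let $\epsilon_g\to0$ with $\max\im z_\ell=o(\epsilon_g)$, and let $\Pi$ be the spectral projection onto $[E-\epsilon_g,E+\epsilon_g]$. Let $\phi$ be a Gaussian field with covariance $\Pi\im G(z_\ell)$. By the maximal bound above, $\phi$ satisfies the hypotheses of Proposition \ref{gauss}, and the part $(1-\Pi)\im G$ is negligible at a random frame.

For real $f$, the variable $Y(p)=\la\phi,f_p\ra$ has variance $\sigma_f(p)=\la\Pi\im G f_p,f_p\ra$. By \eqref{young},
\[\Av_{p'}\operatorname{Cov}(Y(p),Y(p'))^2\prec\frac{\sigma_f(p)}{N\im z_\ell}.\]
So the empirical characteristic function of $Y$ has variance tending to $0$, and it equals $\Av e^{-x^2\sigma_f(p)/2}+o(1)$. By Proposition \ref{gauss} its limit is Gaussian. Uniqueness of Laplace transforms shows that $\sigma_f(p)$ is asymptotically independent of $p$. Hence $\im\G$ is almost surely $\mathsf G$-invariant. That is, $M=R+i\sigma$ with $R$ real and $\sigma\geq0$ a scalar.

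By Proposition \ref{inv}(1), $\im\dot M=\sigma(BR+RB)$ is a scalar matrix. By \eqref{sum} its diagonal entries tend to $0$, so it vanishes. The same holds for all translates of $R$, by invariance of the law and continuity. Lemma \ref{alg} gives $\sigma R=0$. Apply Proposition \ref{inv}(1) again, to $\im M_{00}\re M_{11}$. This gives $\sigma(1-\sigma^2)B_{11}=0$, proving the dichotomy.

\smallskip\noindent\underline{Step 2: continuity in the scale.}
Put
\[q(X,z)=\Av\,\chi_2\frac{\sigma(p)}{1+\sigma(p)},\qquad \sigma(p)=\frac{\im\la G(z)(f_0)_p,(f_0)_p\ra}{\pi\rho}.\]
For $u=G(z)(f_0)_p$ we have $\|u\|^2=\pi\rho\,\sigma(p)/\im z$, and $|\partial_A\sigma(p)|\prec\|A\|_\infty(1+\|u\|^2)$. So $|\partial_Aq|\prec\|A\|_\infty/\im z$. Halving $\im z$ changes $q$ by at most a factor $2$. By Step 1, under any family as above, all limits of $q$ lie in $\{0,\frac12\}$.

Let $z_0,\dots,z_k=z$ have the same real part, with imaginary parts halving at each step. Choose $\im z_0\to0$ so slowly that $q(X,z_0)\to\frac12$, which is possible by \eqref{loc}. Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac13,1]$. Put $q_\ell=q(X,z_\ell)$ and
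\[\theta_\ell=\vartheta(q_\ell)\prod_{j<\ell}(1-\vartheta(q_j)).\]
Then $\sum\theta_\ell\le1$, and by \eqref{lip}
\[\E\,\chi\sum|L\theta_\ell|\prec\sum_\ell\frac1{N\im z_\ell}\to0 .\]
Where $\theta_\ell>0$ we have $\frac18\le q_\ell\le\frac13$. So the middle condition in \eqref{wts} must fail along every subsequence, that is, $\E\,\chi\sum\theta_\ell\to0$. Since $\sum\theta_\ell=1$ when $q_k\le\frac14$, we have $q(X,z)>\frac14$ with probability tending to $1$. Step 1, for the single parameter $z$, now gives $M=i$.
\end{proof}

\subsection{At the scale $1/N$}
For independent uniform frames $p_1,\dots,p_m$, we lift $G$ to the union of $m$ disks. Limit kernels are defined as before, with $M$ indexed by $\{1,\dots,m\}\times\mathbb Z$. Proposition \ref{meso} still gives $M=i$. Indeed, for $f,f'\in C_c^\infty$,
\[\Av_{p'}|\la Gf_p,f'_{p'}\ra|^2\prec\frac{\im\la G f_p,\bar f_p\ra}{N\im z}.\]

\begin{proposition}\label{micro}
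Let $n=0$ and $z=E+w/(N\rho)$. Then $\tilde G$ converges in law, locally uniformly in $\im w>0$. The limit matrix $M(w)$ is independent of $E$ and is given by the series \eqref{K}, with one Gaussian coordinate for each index. For every finite $J$ and every unitary $V$, the processes $C^J(\cdot)$ and $VC^J(\cdot)V^T$ have the same law.
\end{proposition}
\begin{proof}
\underline{Step 1: the form of a limit.}
Let $\phi_j$ be an orthonormal real eigenbasis with eigenvalues $\lambda_j$. Put $\mu_j=N\rho(\lambda_j-E)$, and let $\xi_j$ be the lift of $\sqrt N\phi_j$. Pass to a joint limit of these, of $\tilde G$, and of the empirical laws of the $\xi_j$. We identify the limit wave $\xi_j$ with its vector of Fourier coefficients. We condition on $E$ throughout.

A shift of $E$ by $O(1/N)$ changes its law by $o(1)$. So $M(\cdot)$ and $\{\mu_j\}$ are stationary under real translations. By Lemma \ref{weyl}, $\{\mu_j\}$ has intensity at most $1$. By Proposition \ref{meso} and a diagonal argument, $M(iy)\to i$ in probability as $y\to\infty$. The Herglotz representation therefore reads
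\begin{equation}\label{herg}
M(w)=i+\frac1\pi\lim_{y\to\infty}\sum_j\xi_j\xi_j^T\Big(\frac1{\mu_j-w}-\frac1{\mu_j-iy}\Big).
\end{equation}
By Proposition \ref{gauss}, the limit empirical law of finitely many $\xi_j$ is Gaussian. It is $\mathsf G$-invariant, so its covariance is $\Sigma_{jk}\delta_{ab}$ for a random matrix $\Sigma$. Orthonormality gives $\Sigma\le1$. The mean of $\im M_{00}(iy)$ is the intensity of $\sum\Sigma_{jj}\delta_{\mu_j}$, and it is at least $1$ by Fatou's lemma. Hence $\Sigma=1$, and $\{\mu_j\}$ has intensity $1$. In particular, the coordinates of the $\xi_j$ are independent standard Gaussians, independent of $\{\mu_j\}$.

\smallskip\noindent\underline{Step 2: unitary invariance.}
All index sets of a given size now give the same law. So we may take $J=\{1,5,10,15,\dots\}$, cut off at that size, in the first disk. Then $B^J$ has rank one, by Lemma \ref{alg}. For $c\ne a$ we have $\E|M_{ca}(w)|^2=\pi^{-2}\E\sum|\mu_j-w|^{-2}<\infty$. Thus Proposition \ref{inv}(2) applies to any smooth function $\Xi$ of $C^J(w_1),\dots,C^J(w_l)$.

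The term $TM-MT$ contributes zero, because the law of $M$ is invariant under orthogonal conjugation. Consider a term $M_{ac}B_{cc'}M_{c'b}$ with $a,b\in J$ and $c\notin J$. If $c\ne c'$, it contributes zero, as we see by changing the sign of the coordinate $c$. If $c=c'$, its conditional mean given $\{\mu_j\}$ and the coordinates in $J$ is $B_{cc}\,\partial_wM_{ab}/\pi$. This contributes zero by stationarity. The sum over $c,c'$ converges absolutely by \eqref{sum}.

What remains is the vector field $B^J+M^JB^JM^J$, which in terms of $C=C^J$ is
\[\dot C=i(B^JC+CB^J).\]
The orthogonal conjugates of $B^J$ span all real symmetric matrices $B'$. Hence the law of $C(\cdot)$ is invariant under $C\mapsto e^{iB'}Ce^{iB'}$. The matrices $e^{iB'}$ generate the unitary group.

\smallskip\noindent\underline{Step 3: the points.}
Almost surely no $\mu_j$ is $0$, so $C^J(0)$ is symmetric and unitary. By Step 2 it has law $\mathrm{COE}(k)$, where $k=|J|$. Thus $M^J(0)$ has eigenvalues $-\cot(\theta_i/2)$, where the $\theta_i$ are COE eigenangles. On the other hand, \eqref{herg} gives
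\[\frac\pi kM^J(0)=\sum_j\frac{\xi_j\xi_j^T-1}{k\mu_j}+\frac ck\]
for a random scalar $c$ independent of $J$. Given $\{\mu_j\}$, the terms with $|\mu_j|>R$ have mean square Hilbert--Schmidt norm at most $2\sum_{|\mu_j|>R}\mu_j^{-2}$. In the other terms, the vectors $\xi_j/\sqrt k$ become orthonormal as $k\to\infty$. So away from $0$ the eigenvalues of $\frac\pi kM^J(0)$ converge to the $1/\mu_j$. Hence $\{\mu_j\}$ is the limit of $\{-k\theta_i/2\pi\}$, which is $\mathrm{Sine}_1$.

This process has logarithmic number variance \cite{Me}. It follows that $K(iy)\to i$, so \eqref{herg} agrees with \eqref{K}.
\end{proof}

\section{Adding a cusp}\label{s:cusp}
Let $x_1,\dots,x_m\in X$ be the base points of frames $p_i$, and let $X'=X\setminus\{x_i\}$ carry its complete hyperbolic metric $e^{2\upsilon}\me$. Put $V=e^{2\upsilon}-1\geq0$. The curvature equation is $\Delta\upsilon+V=2\pi\sum\delta_{x_i}$. Hence $\int V=2\pi m$ and $(\Delta+2)\upsilon\le2\pi\sum\delta_{x_i}$.

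Suppose that the injectivity radii at the $x_i$ and their mutual distances tend to infinity. The maximum principle gives
\begin{equation}\label{V}
V\prec\sum W_{2,p_i}\qquad\text{outside fixed small disks around the }x_i .
\end{equation}
Near $x_i$, the Schwarz lemma places the new metric between the complete metrics of $\D^*=\D\setminus\{0\}$ and of a large punctured ball. So it converges to the metric of $\D^*$. This is the parabolic cylinder, with height $y=-\frac1{2\pi}\log|\zeta|$.

\subsection{A cusp is a random puncture}
\begin{proposition}\label{fill}
Puncture a Weil--Petersson random $X\in\M_{g,n}$ at a uniform point $x$. The total variation distance between the law of $X'$ and the Weil--Petersson measure on $\M_{g,n+1}$ tends to $0$.
\end{proposition}
\begin{proof}
We first show that the density of the Weil--Petersson volume of $\M_{g,n+1}$ with respect to $dX\,dx$ tends to a universal positive constant as $\inj(x)\to\infty$. This will be uniform over $X$ with systole at least $r$.

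The cotangent space at $X'$ is spanned by an orthonormal basis $q_1,q_2,\dots$ of the holomorphic quadratic differentials of $X$, together with $q_0=(d\zeta^2/\zeta)_p$. The latter has a simple pole at $x$ with normalised residue. The density is a constant divided by the Gram determinant of $q_0,q_1,\dots$ for the metric of $X'$. Let $\Pi$ be the Bergman projection of $X$, and put $\mathsf d=(1-e^{-2\upsilon})^{1/2}$ and $q=\Pi(e^{-2\upsilon}q_0)$. The determinant is
\[\det(1-\mathsf d\,\Pi\,\mathsf d)\,\Big(\|e^{-\upsilon}q_0\|^2-\la(1-\Pi\,\mathsf d^2\,\Pi)^{-1}q,\bar q\ra\Big).\]
The kernel of $\Pi$ is bounded on the diagonal and converges near $x$ to that of $\D$. By \eqref{V}, the integral of $\mathsf d^2$ outside a large ball is small. So $\mathsf d\Pi\mathsf d$ converges in trace norm to its counterpart on $\D$. That operator is compact, and has norm less than $1$ because $\mathsf d<1$ almost everywhere. Similarly, $e^{-\upsilon}q_0$ converges in $L^2$. Finally $\|q\|\to0$, because its counterpart on $\D$ vanishes by rotation symmetry. This proves the claim.

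It remains to check that under both measures $\inj_X(x)\to\infty$ in probability, and the systole of $X$ is bounded below in probability. For the first measure this follows from Lemma \ref{typ}.

For the second, Lemma \ref{typ}(2) embeds a horoball $\{0<|\zeta|<1-o(1)\}$ in $X'$. By the Schwarz lemma, the metric of $X$ is at most $1+o(1)$ times that of $\D$ on compact subsets of the disk. The area of $\D^*$ exceeds that of $\D$ by exactly $2\pi$, in the sense of the integral of the difference, while $\int V=2\pi$. Hence the metric of $X$ converges to that of $\D$ in $L^1_{\rm loc}$, and then locally smoothly by the curvature equation. Thus $\inj_X(x)\to\infty$. By \eqref{V}, a short geodesic of $X$ gives a comparably short geodesic of $X'$. So the systole bound follows from Lemma \ref{typ}(1).
\end{proof}

\subsection{From the resolvent to the scattering matrix}
Work on $m$ disks, and put $\mathcal H_\pm=L^2(e^{\pm3d/2})$. For $F\in\mathcal H_+$ let $\hat F_a=\la F,e_a\ra$. Fix a smooth radial function $\vartheta$ that vanishes near the origin and equals $1$ for $d\ge1$.

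Given a limit kernel $\G$ and $c\in\C^m$, we look for an eigenfunction $\Ei$ of the $m$ cylinders $\D^*$ with eigenvalue $E$. Its nonzero modes must decay in the cusps, its zeroth modes are $cy^s+c'y^{1-s}$ with $c'$ unknown, and we require
\begin{equation}\label{prob}
\vartheta\Ei\in\mathcal H_-,\qquad \vartheta\Ei=\G F,\quad\text{where } F=(\Delta_\D-E)(\vartheta\Ei).
\end{equation}

We rewrite this in modes. Define $\check U$ by $\vartheta\Ei=PF+\pi\rho\sum\check U_ae_a$. Then \eqref{prob} says that $\check U=M\hat F$. The pair $(\hat F_a,\check U_a)$ determines the $a$-th mode of $\Ei$, since it gives the incoming and outgoing parts of that mode as $d\to\infty$. For $a\ne0$ there is one decaying solution, and it is real. The solution $y^s$ is outgoing as $d\to\infty$, which means $\check U_0=i\hat F_0$. So there are angles $\delta_a\in\R$ and a number $\lambda\in\C$, depending only on $E$, such that in each disk
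\begin{equation}\label{modes}
\begin{gathered}
\hat F_a\cos\delta_a=\check U_a\sin\delta_a\quad(a\ne0),\\
\hat F_0=\lambda c+\bar\lambda c',\qquad \check U_0=i\lambda c-i\bar\lambda c'.
\end{gathered}
\end{equation}
Green's formula for $y^s$ gives $\pi\rho|\lambda|^2=t$.

\begin{lemma}\label{trans}
Suppose that $z\to E$ with $\im z>0$, and that $\tilde G\to\G$. Assume that, for $F\in\mathcal H_+$, the equality $\im\la\bar F,\G F\ra=0$ forces $\hat F=0$. Then \eqref{prob} has a unique solution, with $c'=S[\G]c$ for a matrix $S[\G]$. The block of $S_{X'}$ belonging to the new cusps converges to $S[\G]$.
\end{lemma}
\begin{proof}
If $c=0$, then \eqref{modes} gives
\[0\le\im\la\bar F,\G F\ra=\pi\rho\im\sum\overline{\hat F_a}\check U_a=-t|c'|^2 .\]
So $\hat F=0$, then $\check U=0$, and $\Ei=0$. This proves uniqueness.

Let $\Ei'$ be the combination, with coefficients $c$, of the Eisenstein series of the new cusps of $X'$. Cut it off by $\vartheta$ near each $x_i$ to get $U\in L^2(X)$. Then
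\[U=G(z)\big([\Delta,\vartheta]\Ei'+zVU\big).\]
Lift the source to the $m$ disks. We keep the commutator near the origins, and distribute $zVU$ with the partition of unity $e^{-2d}/\sum W_{2,p_i}$. This gives $\tilde U=\tilde GF$ for some $F\in\mathcal H_+$. By \eqref{V}, and by separation of variables in the new cusps,
\[\|F\|_{\mathcal H_+}\prec\|\tilde U\|_{\mathcal H_-}.\]
The operators $\tilde G:\mathcal H_+\to\mathcal H_-$ converge in norm to the compact operator $\G$. So if $\tilde U$ is bounded, a subsequence of $F$ converges weakly and $\tilde U$ converges strongly. The limit solves \eqref{prob}. If $\tilde U$ were unbounded, we could normalise it and obtain a nonzero solution with $c=0$. This is impossible, and the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s:proof}
\subsection{The case that $n$ is fixed}
\begin{proof}[Proof of Theorem \ref{t1}]
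\underline{Part (2).} Apply Proposition \ref{fill} $n$ times. We may assume that the surface is a closed Weil--Petersson random surface, punctured at $n$ independent uniform points. For $u=t+w/D(t)$ we have $z=E+w/(N\rho)+O(N^{-2})$. By Proposition \ref{micro} and Skorokhod's theorem, we may assume that $\tilde G\to\G(w)$ almost surely.

The Gaussian waves $\xi_j$ almost surely span a dense subspace of the waves in $\mathcal H_-$. Since $\im M(w)$ is a positive combination of all the $\xi_j\xi_j^T$, the hypothesis of Lemma \ref{trans} holds for every $w$. So the scattering matrices converge to $S[\G(w)]$. The convergence is locally uniform, by (S2).

To find the law of the limit, let $P_k$ project onto the modes $|a|\le k$, and let $J$ be the set of these modes. Replace $\G$ by $P_k\G$ in \eqref{prob}. This gives the finite system consisting of \eqref{modes} and $\check U=M^J\hat F$. Choose $\delta_0$ with $e^{2i\delta_0}=-\lambda/\bar\lambda$, and let $\delta$ be the diagonal matrix of the $\delta_a$. The matrix
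\[M^\delta=(\sin\delta+\cos\delta\,M^J)(\cos\delta-\sin\delta\,M^J)^{-1}\]
has Cayley transform $e^{i\delta}C^Je^{i\delta}$. Solving the system gives $c'=(K'-i)(K'+i)^{-1}c$, where $K'$ is the block of $M^\delta$ on the $n$ zeroth modes. By Proposition \ref{micro}, $K'(\cdot)$ has the law of $K(\cdot)$. Now $P_k\G\to\G$ in norm. The compactness argument of Lemma \ref{trans} shows that these solutions converge to $S[\G]c$ as $k\to\infty$. Hence $S[\G(\cdot)]$ has the law of $\mathbf S$.

This proves (2) with $X$ and $t$ both random. The process $\mathrm{Sine}_1$ is mixing, because the kernel in Dyson's formula for its correlation functions tends to $0$ at infinity \cite{Me}. So $\mathbf S$ is ergodic under real translations. The conditional laws given $X$ are tight and asymptotically translation invariant, and their mean converges to this ergodic law. They therefore converge to it in probability.

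For the other two parts, fix a sequence of surfaces for which (2) and Lemma \ref{weyl} hold. Only $t$ is random now.

\smallskip\noindent\underline{Part (1).} By Lemma \ref{weyl}, the factor $\mathsf B$ in (S3) varies by $o(1)$ over distances $O(1/N)$. Let $x$ be a Cauchy variable of scale $\kappa$. Since $\Theta$ is inner, in Hilbert--Schmidt norm
\[\E_x\|\Theta(t+x/D)-\Theta(t+i\kappa/D)\|^2=n-\|\Theta(t+i\kappa/D)\|^2 .\]
The right side converges in law to $n-\|\mathbf S(i\kappa)\|^2$, which tends to $0$ with $\kappa$. The law of $t+x/D$ is close in total variation to that of $t$. Hence $S_X(t)$ converges in law to $\mathbf S(0)$. This is $\mathrm{COE}(n)$, by Proposition \ref{micro}.

\smallskip\noindent\underline{Part (3).} Hurwitz's theorem gives convergence in the open half-plane. The function $\det\mathbf S$ is inner and analytic across $\R$. It is therefore a Blaschke product times $e^{iaw}$, with $a\ge0$.

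Regard $\det(K(iy)-i)$ as a polynomial in the vectors $\xi_1,\dots,\xi_n$ attached to the $n$ points nearest to $0$. Its part of top degree is
\[\det(\xi_1,\dots,\xi_n)^2\prod_{j\le n}\frac1{\pi(\mu_j-iy)}.\]
By the small ball inequality of Carbery and Wright \cite{CW}, its modulus exceeds $y^{-n-1}$ with probability tending to $1$. Since $K(iy)\to i$, this shows that $a=0$.

Along an interval, $\arg\det\mathbf S$ increases by $2\pi$ times the number of $\mu_j$ in it, up to $O(n)$. Its derivative is $2\pi$ times the sum of the Poisson kernels of the zeros. By stationarity, the zeros have on average one point per unit length.

On $X$, the measure $\nu_X$ dominates the sum of the Poisson measures of the points of $\mathcal R_X$, a real point contributing a Dirac mass. By Lemma \ref{weyl}, for each $Y$ the mean number of rescaled points in $[0,1]\times[0,Y]$ is at most $1+o(1)$. As $Y\to\infty$, the zeros of $\det\mathbf S$ exhaust this bound. So no additional points accumulate on the real axis, and (3) follows.
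\end{proof}

\subsection{The case that $n$ tends to infinity}
\begin{proof}[Proof of Theorem \ref{t2}(1)]
Let $\theta_n(t)=\frac1n\E\Tr(S^*S)(t+i\gamma)$ on $\M_{g,n}$. By symmetry among the cusps, $\theta_n=\E\sum_a|S'_{an}|^2$, where $S'$ is the scattering matrix of $X'\in\M_{g,n}$. By Proposition \ref{fill} we may take $X'=X\setminus\{x\}$, with $X\in\M_{g,n-1}$ random and $x$ uniform.

Since $N\im z\asymp n\to\infty$, Proposition \ref{meso} gives $\tilde G\to G_0$. For this kernel and $c=1$, the solution of \eqref{prob} is $y^s$. So Lemma \ref{trans} gives $S'_{nn}\to0$. In the notation of its proof, $F$ converges weakly to a radial function with $\hat F_0=\lambda$. Choose a radial $k\in C_c^\infty$ with $\la k,\varphi\ra=\lambda$, and put $U_0=G(z)k_p$. Then, in probability,
\[\im z\,\|U-U_0\|^2=\im\la\overline{F-k},\tilde G(F-k)\ra\to0,\qquad \im z\,\|U_0\|^2\to t .\]

Compare the masses of $U$ and $U_0$ in the old cusps above height $\log g$. By \eqref{V}, the metrics of $X$ and $X'$ agree there up to $1+o(1)$, and their heights are comparable. The nonzero modes are negligible. Since $\gamma\log\log g\to0$, a zeroth mode $cy^{1-s}$ contributes $t|c|^2(1+o(1))$ to $\im z\,\|\cdot\|^2$. By (S1), and because $\la k_p,\Ei_a\ra=(\lambda+o(1))\Ei_a(x)$, we obtain
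\begin{equation}\label{cav}
\sum_a|S'_{an}|^2=\frac{|\lambda|^2}{4t^2}\sum_{a<n}|\Ei_a(x)|^2+o(1)=\frac{\sum_{a<n}|\Ei_a(x)|^2}{t\tanh\pi t}+o(1)
\end{equation}
in probability. Here the $\Ei_a$ are the Eisenstein series of $X$.

The left side is bounded. By (S1), on the support of $\chi$ the right side is dominated by a multiple of $\im\la\bar k_p,Gk_p\ra$. This quantity converges in probability to $t$. Its integral over $I$ converges to the integral of the limit, by \eqref{loc}, so it is uniformly integrable. We may therefore take expectations in \eqref{cav} with the weight $\chi$.

By (S1), $\int_I\sum_a|\Ei_a(x)|^2dt\prec1$ at every point below height $2$. The mass of the nonzero modes above height $1$ is controlled by their mass between heights $1$ and $2$. Since $\{\chi_2<1\}$ has area $o(N)$, we get
\[\sum_a\int_X\chi_2|\Ei_a|^2=\sum_a\|\Lambda\Ei_a\|^2+o(N)\quad\text{in }L^1(I).\]
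Now use (S2) and let $r\to0$. We find
\[\theta_n=\frac{\gamma_*}{\gamma}\,(1-\theta_{n-1})+o(1)\quad\text{in }L^1(I).\]
The same relation holds with $n$ replaced by $n-1,n-2,\dots$, for any fixed number of steps. If $\beta$ is so large that $\gamma_*\le\gamma/2$ on $I$, this recursion is a contraction. Its fixed point is $\gamma_*/(\gamma_*+\gamma)$, which proves (1) for large $\beta$. The function
\[\beta\mapsto\frac1n\E\Tr\big(S(t+i\beta n/N)\,S(t+i\bar\beta n/N)^*\big)\]
is holomorphic in $\beta$ and, by (S2), bounded on compact subsets of $\re\beta>0$. Vitali's theorem extends (1) to all $\beta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(2)]
We restrict all expectations to a set of probability tending to $1$ on which Lemma \ref{weyl} holds uniformly. Let $\mathcal K=H^2\ominus\Theta H^2$, where $H^2$ is the Hardy space of $\C^n$-valued functions on the upper half-plane. For any orthonormal basis $(\mathsf e_k)$ of $\mathcal K$, the formula for its reproducing kernel gives
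\begin{equation}\label{rk}
\sum_k|\mathsf e_k(t+i\gamma)|^2=\frac{\Tr(1-\Theta\Theta^*)(t+i\gamma)}{4\pi\gamma}.
\end{equation}
For $\gamma=0$ the sum is $\frac1{2\pi}\partial_t\arg\det\Theta$.

Let $\varpi(u)=\int e^{iuT}\varpi_0(T)\,dT$ with $\varpi_0\in C_c^\infty((0,A))$, and put $\varpi^*(u)=\overline{\varpi(\bar u)}$. Using the unitary Fourier transform, define a positive measure on $[-A,\infty)$ by
\[d\mathfrak m(T)=\sum_k|\widehat{\varpi^*\mathsf e_k}(T)|^2\,dT .\]
Let $\mathfrak e$ be the sum of $|\varpi|^2$ over the real points of $\mathcal R_X$. By \eqref{rk} and Lemma \ref{weyl},
\begin{equation}\label{tot}
\mathfrak m(\R)+\mathfrak e\le\int|\varpi|^2D\,dt+o(N).
\end{equation}

By Plancherel's theorem, $\int e^{-2\gamma T}d\mathfrak m$ is the integral over $t$ of \eqref{rk} against $|\varpi^*(t+i\gamma)|^2$. Take $\gamma=\beta n/N$. On compact subsets of $\R\setminus\{0\}$, replacing $\Theta$ by $S$ changes the trace in \eqref{rk} by $O(\gamma\deg\mathsf B)=o(n)$. So part (1) applies there; negative $t$ follow by complex conjugation.

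The frequencies outside a large such compact set contribute little. Indeed, $|\varpi^*\mathsf e_k|^2(t+i\gamma)$ is at most $e^{2A\gamma}$ times the Poisson average of its boundary values, and Lemma \ref{weyl} controls the sum of these. Since $n=4\pi\gamma_*D$, we get
\[\E\int e^{-2\gamma T}d\mathfrak m=\int|\varpi|^2D\,\frac{\gamma_*}{\gamma_*+\gamma}\,dt+o(N).\]
The right side is the Laplace transform of a mixture of exponential laws with rates $2\gamma_*$. Apply the continuity theorem for Laplace transforms, and subtract from \eqref{tot}. For $T=T_1N/n$ with $T_1>0$ fixed, we obtain
\begin{equation}\label{tail}
\E\big(\mathfrak m([T,\infty))+\mathfrak e\big)\le\int|\varpi|^2D\,e^{-2\gamma_*T}\,dt+o(N).
\end{equation}

It remains to bound resonances by this tail, using a form of Weyl's inequality between eigenvalues and singular values. Let $u_1,\dots,u_l$ be zeros of $\det\Theta$, counted with multiplicity. Factor them off successively, so that $\Theta=\mathsf B_1\cdots\mathsf B_l\Theta'$ with $\Theta'$ inner. Here $\mathsf B_k$ multiplies a unit vector $v_k$ by $(u-u_k)/(u-\bar u_k)$ and fixes its orthogonal complement. The functions
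\[\mathsf e_k(u)=\sqrt{\frac{\im u_k}\pi}\ \frac{\mathsf B_1\cdots\mathsf B_{k-1}v_k}{u-\bar u_k}\]
are orthonormal in $\mathcal K$. On $\R$, the function $|\mathsf e_k|^2$ is the Poisson kernel of $u_k$. Hence $e^{iTu_k}\varpi(u_k)$ is the Hermitian inner product of $e^{iTu}\mathsf e_k$ with $\varpi^*\mathsf e_k$. The first of these is a unit vector with Fourier transform supported in $[T,\infty)$. Therefore
\[\sum_{u\in\mathcal R_X}|\varpi(u)|^2e^{-2T\im u}\le\mathfrak m([T,\infty))+\mathfrak e .\]

Combine this with \eqref{tail}, and let $|\varpi|^2$ approximate the indicator of an interval $I'\subset I$. Take $I'$ so short that $\max_{I'}(1-\epsilon)\gamma_*\le(1-\frac\epsilon2)\min_{I'}\gamma_*$. The expected number of points in question above $I'$ is then at most
\[\exp\big(-\epsilon T\min_{I'}\gamma_*\big)\int_{I'}D\,dt+o(N).\]
Since $T\gamma_*\asymp T_1$, we let $T_1\to\infty$ and conclude that this number is $o(N)$. Summing over finitely many $I'$ and applying Markov's inequality completes the proof.
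\end{proof}

\section{One open question on resonances}\label{s:open}
Theorem \ref{t2} allows $o(g)$ exceptional resonances. In the random matrix model, the exceptions disappear once the number of channels is much larger than the logarithm of the number of levels. Our use of the spectral gap also stops at $n\asymp\sqrt g$, although the small eigenvalues found in \cite{SW} should not affect the spectrum above $\frac14$.

\begin{que}
Assume that $\log g\ll n\ll g$. Does the minimum of $\gamma/\gamma_*(t)$ over the points $t+i\gamma\in\mathcal R_X$ with $t\in I$ tend to $1$ in probability?
\end{que}

\begin{thebibliography}{99}
\bibitem{ABL} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.
\bibitem{AW} M. Aizenman and S. Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields 163 (2015).
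\bibitem{BS} \'A. Backhausz and B. Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. 47 (2019).
\bibitem{BlS} R. Bl\"umel and U. Smilansky, \emph{Random-matrix description of chaotic scattering: semiclassical approach}, Phys. Rev. Lett. 64 (1990).
\bibitem{BO} A. Borodin and G. Olshanski, \emph{Infinite random matrices and ergodic measures}, Comm. Math. Phys. 223 (2001).
\bibitem{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.
\bibitem{Br} R. Brooks, \emph{Platonic surfaces}, Comment. Math. Helv. 74 (1999).
\bibitem{CW} A. Carbery and J. Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem{FS} Y. Fyodorov and H.-J. Sommers, \emph{Statistics of resonance poles, phase shifts and time delays in quantum chaotic scattering}, J. Math. Phys. 38 (1997).
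\bibitem{Gu} M. Gutzwiller, \emph{Stochastic behavior in quantum scattering}, Physica D 7 (1983).
\bibitem{HHW} Yukun He, J. Huang and X. Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem{H+} Yuxin He, W. Hide, D. Macera, J. Thomas, Y. Wu and H. Zhang, \emph{Nearly optimal spectral gaps for random hyperbolic surfaces with not many cusps}, arXiv:2612.03584.
\bibitem{Hu} G. Huang, \emph{Spectral gaps near one quarter for Weil--Petersson random surfaces with growing cusp number}, arXiv:2611.01477.
\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{LP} P. Lax and R. Phillips, \emph{Scattering theory for automorphic functions}, Princeton Univ. Press, 1976.
\bibitem{LS} E. Le Masson and T. Sahlsten, \emph{Quantum ergodicity for Eisenstein series on hyperbolic surfaces of large genus}, Math. Ann. 389 (2024).
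\bibitem{Me} M. L. Mehta, \emph{Random matrices}, 3rd ed., Elsevier, 2004.
\bibitem{Mi} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).
\bibitem{OA} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint, 2026, github.com/openai/math.
\bibitem{PS} R. Phillips and P. Sarnak, \emph{On cusp forms for co-finite subgroups of $PSL(2,\R)$}, Invent. Math. 80 (1985).
\bibitem{Ru} Z. Rudnick, \emph{GOE statistics on the moduli space of surfaces of large genus}, Geom. Funct. Anal. 33 (2023).
\bibitem{Sa} P. Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull. Amer. Math. Soc. 40 (2003).
\bibitem{SW} Y. Shen and Y. Wu, \emph{Arbitrarily small spectral gaps for random hyperbolic surfaces with many cusps}, arXiv:2203.15681.
\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.
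\bibitem{Tr} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.
\bibitem{VWZ} J. Verbaarschot, H. Weidenm\"uller and M. Zirnbauer, \emph{Grassmann integration in stochastic quantum physics: the case of compound-nucleus scattering}, Phys. Rep. 129 (1985).
\bibitem{Wo} S. Wolpert, \emph{Families of Riemann surfaces and Weil--Petersson geometry}, Amer. Math. Soc., 2010.
\bibitem{ZS} K. \.Zyczkowski and H.-J. Sommers, \emph{Truncations of random unitary matrices}, J. Phys. A 33 (2000).
\end{thebibliography}
\end{document}
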